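\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage,times,microtype,hyperref}
\usepackage{algorithm}
\usepackage[noend]{algorithmic}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\RM}[2]{\mathrm{RM}^{#1}_{#2}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\set}[1]{\{#1\}}
\newcommand{\bit}{\set{0,1}}
\DeclareMathOperator{\poly}{poly}

\title{List Decoding Reed-Muller Codes of Every Order\\ up to the Minimum Distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Reed-Muller codes of fixed order over a fixed field are known to have
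bounded lists at every radius below their minimum distance. The known
bounds, however, are quasi-polynomial in the block length for binary
codes of constant rate, and over general fields they rest on regularity
lemmas and give no polynomial dependence on the gap to the minimum
distance. We address both problems by developing the partitioning
argument that Grigorescu and Peikert introduced for Barnes-Wall
lattices. For the code of order $d$ over $\F_q$, at radius $1-\eps$
times its minimum distance, we obtain two kinds of results:
\begin{enumerate}
\item The worst-case list size is $(2/\eps)^{O(d)}$ for every fixed
  $q$, which is tight up to the constant in the exponent. For every
  fixed $d$ it is $\poly(1/\eps)$, uniformly over all finite fields.
  Over $\F_2$, and for polynomials from the Boolean cube to any Abelian
  group, it is at most $\eps^{-(d+1)}$, by a sharp inequality of
  Parseval type.
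\item For every fixed $q$ and $\eps>0$, the list can be computed in
  deterministic time polynomial in the block length $N$, with an
  exponent independent of the order. Over $\F_2$ the time is
  $O(N^{1.59})\cdot\eps^{-(d+1)}$.
\end{enumerate}
In particular, constant-rate Reed-Muller codes over any fixed field are
list decodable in polynomial time from almost twice as many worst-case
errors as the Johnson bound guarantees.
\end{abstract}

\section{Introduction}

A \emph{Reed-Muller code} consists of the evaluation tables of all
polynomials of bounded degree on a vector space over a finite field. The
\emph{relative distance} $\Delta(f,g)$ between two such tables, or any
two functions on the same finite set, is the fraction of points at which
they differ. If distinct codewords are at relative distance at least
$\delta$, then a received word has at most one codeword at distance less
than $\delta/2$. \emph{List decoding}~\cite{Elias,Woz} allows a larger
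radius, and asks for every codeword inside it. One wants to know how
many such codewords there can be, and how quickly they can be found.

For Reed-Muller codes the natural limit is the minimum distance itself.
At that radius the list around the zero word contains all the
minimum-weight codewords. Their number grows with the number of
variables, and for constant-rate codes over a fixed field it is
super-polynomial in the block length $N$. We therefore consider radius
$(1-\eps)\delta$, where $\eps>0$.

\paragraph{The Johnson bound and beyond.}
The Johnson bound gives short lists for any code of distance $\delta$,
but when $\delta$ is small its radius is only $(\frac12+o(1))\delta$.
First-order Reed-Muller codes can be list decoded up to their minimum
distance~\cite{GL,GRS}. Gopalan, Klivans and Zuckerman~\cite{GKZ}
extended this to binary codes of any fixed order $d$, with a list size
that in our normalization is $O((2^d/\eps)^{8d})$. They conjectured
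that over every fixed field the list size is independent of the number
of variables. This was proved by Gopalan~\cite{Gop} for $d=2$, by
Bhowmick and Lovett~\cite{BL} for prime fields, and by Bhattacharyya and
Bhowmick~\cite{BB} in general.

These results leave two quantitative problems open. The first concerns
growing order. A code of constant rate over a fixed field has
$d=\Theta(\log N)$, and then even the binary bound above is
$N^{\Theta(\log N)}$. To our knowledge, neither polynomial lists nor
polynomial-time decoding had been established for such codes at radius,
say, $0.9\delta$. The second concerns the dependence on $\eps$. The
proofs in~\cite{BL,BB} use the regularity lemmas of higher-order Fourier
analysis, and do not give bounds polynomial in $1/\eps$. The same issue
arises for polynomials from the Boolean cube to an arbitrary Abelian
group. There, Amireddy, Behera, Paraashar, Srinivasan and
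Sudan~\cite{ABPSS25} proved a bound of $\exp(O_d(1/\eps)^{O(d)})$, and
left the correct dependence on $\eps$ open.

\subsection{Contributions}

We solve both problems. Our starting point is the analysis of
Barnes-Wall lattices by Grigorescu and Peikert~\cite{GP}, which
partitions a list according to how the error is shared between the two
halves of the received word. We first fix notation.

\begin{definition}[Reed-Muller code]
Let $\F=\F_q$. For integers $d,n\geq0$, the code $\RM dn$ of order $d$
and block length $N=q^n$ is the set of functions $\F^n\to\F$ computed by
polynomials of total degree at most $d$. Writing $d=a(q-1)+b$ with
$0\leq b<q-1$, let
\[ \delta_d=q^{-a}(1-b/q). \]
\end{definition}

Distinct codewords of $\RM dn$ are at relative distance at least
$\delta_d$, and this is the exact minimum distance when
$d\leq n(q-1)$~\cite{KLP68}. We measure radii in units of $\delta_d$,
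setting
\[ L_d(f,\eta)=\set{P\in\RM dn:\Delta(f,P)\leq\eta\delta_d}. \]
Let $\ell(\eta,d,n)$ be the largest size of this list over all
$f\colon\F^n\to\F$, and let $\ell(\eta,d)=\sup_n\ell(\eta,d,n)$.

\paragraph{Combinatorial bounds.}
Our general upper bound applies as soon as either the field size or the
order is bounded.

\begin{theorem}\label{thm:main}
For every integer $t\geq1$ there is a constant $c_t$ such that, whenever
$\min\set{q,d+1}\leq t$ and $0<\eps\leq1$,
\[ \ell(1-\eps,d)\leq(2/\eps)^{c_t(d+1)}. \]
\end{theorem}

The proof is elementary, and uses no regularity lemma. Over the Boolean
cube we can say much more. For an Abelian group $G$, a polynomial of
degree at most $d$ from $\bit^n$ to $G$ is a function
$\sum_{\abs S\leq d}g_S\prod_{i\in S}x_i$ with all $g_S\in G$. The case
$G=\F_2$ is the binary Reed-Muller code. Write $z_+=\max\set{z,0}$.

\begin{theorem}\label{thm:cube}
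For every Abelian group $G$, all $d,n\geq0$, and every
$f\colon\bit^n\to G$,
\[ \sum_{\deg P\leq d}\bigl(1-2^d\Delta(f,P)\bigr)_+^{\,d+1}\leq1. \]
Hence at most $\eps^{-(d+1)}$ polynomials of degree at most $d$ lie
within distance $(1-\eps)2^{-d}$ of $f$.
\end{theorem}

For $d=1$ and $G=\F_2$, the left side is the sum of the squared Fourier
coefficients of $(-1)^f$, which equals $1$ by Parseval's identity. The
following lower bound uses a construction from~\cite{GKZ,GP}.

\begin{theorem}\label{thm:lower}
Let $d\geq1$, $k\geq0$, $m=\lceil d/(q-1)\rceil$ and
$\eps=1/((q-1)q^k)$. Then $\ell(1-\eps,d,n)\geq q^{km}$ for all
$n\geq m+k$. Moreover, if $q=2$ and $n>d$, then
$\ell(\frac12,d,n)=2^{d+1}$.
\end{theorem}

Thus $\ell(1-\eps,d)=(1/\eps)^{\Theta(d)}$ for every fixed $q$,
uniformly in $d\geq1$ and $\eps\leq q^{-2}$. For $q=2$ and
$\eps=2^{-k}$, the list size lies between $\eps^{-d}$ and
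$\eps^{-(d+1)}$. The last assertion of Theorem~\ref{thm:lower} shows
that the exponent $d+1$ in Theorem~\ref{thm:cube} cannot be lowered.

\paragraph{List-decoding algorithms.}
The lists can also be found efficiently. We charge unit cost for field
operations and for arithmetic on the radius.

\begin{theorem}\label{thm:alg}
There is a deterministic algorithm that computes $L_d(f,1-\eps)$ from
$f\colon\F^n\to\F$, $d$ and $0<\eps\leq1$. Its running time is
$N^{O(1)}\cdot(2/\eps)^{O(d+1)}$, where the implied constants depend
only on $\min\set{q,d+1}$. For $q=2$, the list can be computed in time
$O(N^{\log_23}\log N)\cdot\eps^{-(d+1)}$.
\end{theorem}

\begin{corollary}
For every fixed $q$, the codes $\RM dn$ of all orders $d\leq n(q-1)$ can
be list decoded to radius $(1-\eps)\delta_d$ in deterministic time
$N^{O(\log(2/\eps))}$.
\end{corollary}

For constant $\eps$, Theorem~\ref{thm:lower} with
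$d=\lfloor n(q-1)/2\rfloor$ shows that the exponent must grow like
$\log(1/\eps)$.

\subsection{Proof Overview and Techniques}

\paragraph{Combinatorial bounds.}
Cut $\F^n$ into $q$ parallel slices, and reveal a codeword one slice at
a time, beginning with the least corrupted. Each revealed slice lowers
the order of the remaining problem by one. This is the recursion behind
the global decoder of~\cite{GKZ}. Multiplying the worst-case list sizes
of the successive slices is wasteful. The idea we take from~\cite{GP} is
that these worst cases cannot occur together: a slice with enough errors
to be ambiguous leaves fewer errors for all the later slices
(Lemma~\ref{lem:tradeoff}).

On the Boolean cube we use a continuous form of this idea. Each
polynomial gets the weight that appears in Theorem~\ref{thm:cube}, and
is viewed as an edge joining its two halves. Edges whose halves are both
within the minimum distance of the received word form a matching. By
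convexity, a matching edge weighs no more than the average of its
endpoints. We show that the surplus pays for all the other edges at
those endpoints. The induction then loses nothing when a variable is
added.

Over larger fields the matching property fails, and the proof has two
stages. The first is a partitioning argument. At the first ambiguous
slice, either the gap to the minimum distance grows by a definite
factor, or all the later slices are decoded at a radius below the
minimum distance of the code of the \emph{next higher} order. At such
radii we bound the list size independently of the order, by summing
along the lines in a random direction. This already gives lists of size
$\poly(N)$.

The second stage removes the dependence on $n$, by showing that
restriction to a random hyperplane preserves almost all of a list.
Suppose that two list members coincide on a hyperplane
$\set{\lambda(x)=a}$. For all but a few hyperplanes, their difference
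must have the form $\Gamma(x,\lambda(x))$, where $\Gamma(x,y)$ belongs
to a small family that does not depend on $\lambda$. For a typical
$\lambda$, the value $\lambda(x)$ behaves like a fresh random variable
$y$. But a polynomial that depends on a fresh variable is at least the
minimum distance away from every function of $x$ alone. Both stages use
bounds for lower orders at a slightly smaller radius, so we prove them
together by induction.

\paragraph{List-decoding algorithms.}
Our decoders also go slice by slice, but they subtract the errors
already seen from the radius of each later call. The recursion can
branch over a long list only after a definite decrease in both radius
and order. This happens boundedly many times along any chain of calls,
so the running time involves only a bounded power of the list size. Over
$\F_2$, Theorem~\ref{thm:cube} lets us sum the costs of the branches
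with the appropriate weights.

\subsection{Comparison with Barnes-Wall Lattices}

Barnes-Wall lattices are built by the rule $[u,u+(1+i)v]$, and binary
Reed-Muller codes by the rule $[u,u+v]$. In both cases the normalized
errors $\eta_0,\eta_1$ for $u$ and $v$ satisfy
$\eta=\frac12\eta_0+\eta_1$. From this relation, Grigorescu and
Peikert~\cite{GP} derive a list size of $N^{O(\log(1/\eps))}$ for the
lattices. Their recurrence carries over to binary codes, but it loses a
factor at each of the $n$ levels. For lattices, such growth with $n$ is
unavoidable~\cite{GP}. Our theorems show that for codes only the order
matters.

The algorithms differ more. As explained in~\cite{GP}, the standard
analysis of the sequential decoder of~\cite{GKZ} gives time
$\poly(N)\cdot\ell^{d}$ for lists of size $\ell$. The lattice decoder
avoids this blowup by means of an isometry that mixes the two halves of
a vector. We use no such isometry, and instead apply the partitioning
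idea to the running time itself.

\subsection{Other Related Work}

Pellikaan and Wu~\cite{PW} list decode Reed-Muller codes up to a
Johnson-type radius. For binary codes of \emph{fixed} order, Dumer,
Kabatiansky and Tavernier~\cite{DKT} give nearly linear-time decoders
that approach the minimum distance. We do not improve the dependence on
$N$ in that regime. Kaufman, Lovett and Porat~\cite{KLP} study list
sizes beyond the minimum distance. For growing prime fields and $d<q$,
Bhowmick and Lovett~\cite{BL2} bound the list size at radius
$\delta_d-q^{-s}$ by $q^{c(d,s)}$. Theorem~\ref{thm:main} makes this
exponent linear in $s$, for fields of any characteristic.

For group-valued polynomials on the cube, a $\poly(1/\eps)$ bound was
known for $d=1$~\cite{ABPSS24}; see~\cite{ABSS} for sums of juntas on
larger grids. Reed-Solomon codes over prime fields have recently been
list decoded up to capacity~\cite{BCPZZ}. In that setting the field is
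at least as large as the block length. For a survey of list decoding of
polynomial codes, see~\cite{KRZ}.

\paragraph{Organization.}
Section~\ref{sec:comb} contains the upper and lower bounds on list size,
and Section~\ref{sec:alg} the algorithms. Section~\ref{sec:open}
describes what remains open.

\section{Combinatorial Bounds}\label{sec:comb}

All hyperplanes below are affine. Composition with an affine map does
not increase degree, so we may speak of codewords of order $d$ on any
affine subspace. We often use the unique-decoding bound: at most one
codeword of order $d$ is at distance less than $\delta_d/2$ from a given
word.

\subsection{Helpful Lemmas}

\begin{fact}\label{fact:basic}
For every $d\geq0$:
\begin{enumerate}
\item $\delta_{d+q-1}=\delta_d/q$, and $\delta_d\geq q^{-d}$.
\item $\delta_d\leq(1-j/q)\,\delta_{d-j}$ for
  $0\leq j\leq\min\set{d,q-1}$.
\item A codeword of order $d$ that vanishes on $d+1$ hyperplanes with
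  linearly independent normals is zero.
\end{enumerate}
\end{fact}

\begin{proof}
If $b=i\bmod(q-1)$, then $\delta_{i+1}/\delta_i=(q-b-1)/(q-b)$. This
gives the first item. Any $j\leq q-1$ consecutive ratios have distinct
values of $b$, so their product is at most
$\prod_{b<j}\frac{q-b-1}{q-b}=1-j/q$. For the third item, choose
coordinates in which the hyperplanes are $x_1=0,\ldots,x_{d+1}=0$. The
reduced polynomial of the codeword (with individual degrees below $q$)
is then divisible by $x_1\cdots x_{d+1}$.
\end{proof}

Let $n\geq1$ and $s=\min\set{q,d+1}$, and write points of $\F^n$ as
$(x,y)\in\F^{n-1}\times\F$. For a tuple $a=(a_0,\ldots,a_{s-1})$ of
distinct field elements, put $\pi_j(y)=\prod_{i<j}(y-a_i)$. Since $y^k$
is a linear combination of $\pi_0,\ldots,\pi_k$ for $k<s$, every
$P\in\RM dn$ has a unique Newton expansion
\begin{equation}\label{eq:newton}
P(x,y)=\sum_{j<s}\pi_j(y)Q_j(x),\qquad Q_j\in\RM{d-j}{n-1}.
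\end{equation}
If $P$ vanishes on the slices $y=a_0,\ldots,a_{j-1}$, then
$Q_0=\cdots=Q_{j-1}=0$. In that case $P$ has degree at most $d-j$ on the
slice $y=a_j$ if $j<s$, and $P=0$ if $j=s$.

For a received word $f$, define
\begin{equation}\label{eq:residual}
f_j(x)=\frac{f(x,a_j)-\sum_{i<j}\pi_i(a_j)Q_i(x)}{\pi_j(a_j)},\qquad
\rho_j=\Delta(f_j,Q_j),\qquad\eta_j=\frac{\rho_j}{\delta_{d-j}}.
\end{equation}
The word $f_j$ depends only on $f$, $a$ and $Q_0,\ldots,Q_{j-1}$, and
$\rho_j$ is the distance between $f$ and $P$ on the slice $y=a_j$. Call
$a$ \emph{sorted} for $f$ and $P$ if $\rho_0\leq\cdots\leq\rho_{s-1}$
and the distance on every other slice is at least $\rho_{s-1}$. A sorted
tuple always exists.

\begin{lemma}\label{lem:tradeoff}
If $P\in L_d(f,\eta)$ and $a$ is sorted for $f$ and $P$, then
$\eta_j\leq\eta-\frac1q\sum_{i<j}\eta_i$ for every $j<s$.
\end{lemma}

\begin{proof}
Summing over slices gives
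$\sum_{i<j}\rho_i+(q-j)\rho_j\leq q\eta\delta_d$. By
Fact~\ref{fact:basic}, $\rho_i\geq\eta_i\delta_d$ and
$(q-j)\rho_j\geq q\eta_j\delta_d$.
\end{proof}

A hyperplane $H$ is \emph{$\tau$-atypical} for a set $E\subseteq\F^n$ if
the densities of $E$ in $H$ and in $\F^n$ differ by more than $\tau$.

\begin{lemma}\label{lem:sampling}
At most $q^2/\tau^2$ hyperplanes are $\tau$-atypical for any given set
$E$.
\end{lemma}

\begin{proof}
Choose one atypical $H$ from each parallel class that has one. Under the
uniform probability measure, the functions $1_H-1/q$ are orthogonal,
have squared norm at most $1/q$, and satisfy
$\abs{\langle1_E,1_H-1/q\rangle}>\tau/q$. By Bessel's inequality there
are at most $q/\tau^2$ of them. Each class has $q$ members.
\end{proof}

\subsection{Beyond the Johnson Bound: The Boolean Cube}

In this subsection, the \emph{slack} of a polynomial $P$ of degree at
most $d$ is
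\[ \sigma_d(f,P)=1-2^d\Delta(f,P)\leq1. \]
We use the standard fact that two distinct polynomials of degree at most
$d$ from $\bit^n$ to an Abelian group are at distance at least $2^{-d}$
(see, e.g.,~\cite{ABPSS25}). For $\alpha,\beta\geq0$, define the
convexity gap
\[ J(\alpha,\beta)=\frac{\alpha^{d+1}+\beta^{d+1}}2
-\Bigl(\frac{\alpha+\beta}2\Bigr)^{d+1}\geq0. \]

\begin{lemma}\label{lem:convex}
If $d\geq1$ and $0\leq b<\alpha\leq1$, then
\[ J(\alpha,b)\geq\Bigl(\frac{\alpha-b}{1-b}\Bigr)^{d+1}\cdot
\frac{1-b}2\cdot\Bigl(1-\Bigl(\frac{1+b}2\Bigr)^d\Bigr). \]
\end{lemma}

\begin{proof}
Let $m=(1+b)/2$. The case $\alpha=1$ follows from the identity
\[ J(1,b)-(1-m)(1-m^d)=b\Bigl(\frac{1+b^d}2-m^d\Bigr) \]
and the convexity of $z^d$. In general, let
$\mu=(\alpha-b)/(1-b)\in(0,1]$. The function $z\mapsto J(z+\alpha-b,z)$
is nondecreasing on $z\geq0$, because its derivative is $d+1$ times a
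convexity gap of $z^d$. Comparing $z=b$ with $z=\mu b$ gives
$J(\alpha,b)\geq J(\mu,\mu b)=\mu^{d+1}J(1,b)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cube}]
We induct on $n$, for all $d$ at once. All sums have nonnegative terms,
so $G$ may be infinite. If $n=0$, only $P=f$ has positive slack. If
$d=0$, the sum is $\sum_{g\in G}\Pr_x[f(x)=g]=1$. So let $n,d\geq1$.

Split $f=[f_0,f_1]$ and $P=[u,w]$ according to the last variable. Then
$P$ has degree at most $d$ exactly when $u$ and $w$ have degree at most
$d$ and $w-u$ has degree at most $d-1$. Regard these $P$ as the edges of
a bipartite graph, whose left and right vertices are the possible halves
$u$ and $w$. Put $\alpha(u)=\sigma_d(f_0,u)$ and
$\beta(w)=\sigma_d(f_1,w)$, and call a vertex \emph{positive} if this
value is positive. Give the edge $[u,w]$ the weight
\[ \sigma_d(f,[u,w])_+^{\,d+1}
=\Bigl(\frac{\alpha(u)+\beta(w)}2\Bigr)_+^{d+1}. \]
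We must show that the total weight is at most $1$.

Fix a left vertex $u$. For each neighbor $w$ we have
$\sigma_{d-1}(f_1-u,w-u)=(1+\beta(w))/2$. By induction,
\begin{equation}\label{eq:nbrs}
\sum_{w\sim u}\Bigl(\frac{1+\beta(w)}2\Bigr)_+^d\leq1.
\end{equation}
Distinct neighbors $w,w'$ of $u$ differ by a polynomial of degree at
most $d-1$. So $\Delta(w,w')\geq2^{1-d}$, and the triangle inequality
gives
\begin{equation}\label{eq:pair}
\beta(w)+\beta(w')\leq0.
\end{equation}
The symmetric statements hold for right vertices. By~\eqref{eq:pair},
the edges with two positive endpoints form a matching. Edges with no
positive endpoint have weight zero. Charge each remaining edge to its
unique positive endpoint, and let $X(z)$ be the total weight charged to
a positive vertex $z$.

Let $u$ be positive and $\alpha=\alpha(u)$. If $u$ is matched to $w_0$,
put $b=\beta(w_0)$; otherwise put $b=0$. We claim that
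\begin{equation}\label{eq:charge}
X(u)\leq\begin{cases}J(\alpha,b)&\text{if $u$ is matched,}\\
\alpha^{d+1}/2&\text{otherwise.}\end{cases}
\end{equation}
Every edge $[u,w]$ charged to $u$ has $\beta(w)\leq-b$. In the matched
case this is by~\eqref{eq:pair}, and in the unmatched case it is by
definition. If $b\geq\alpha$, then $X(u)=0$. Otherwise let
$\mu=(\alpha-b)/(1-b)\leq1$. For all $\beta\leq-b$ we have
$\alpha+\beta\leq\mu(1+\beta)$, since equality holds at $\beta=-b$ and
the left side has slope at least that of the right. Also
$1+\beta\leq1-b$. Summing over the charged edges,
\[ X(u)\leq\mu^{d+1}\cdot\frac{1-b}2\cdot
\sum_{\substack{w\sim u\\ \beta(w)\leq0}}
\Bigl(\frac{1+\beta(w)}2\Bigr)_+^d. \]
If $u$ is unmatched, then $\mu=\alpha$ and the last sum is at most $1$
by~\eqref{eq:nbrs}. If $u$ is matched, the sum omits $w_0$, so it is at
most $1-((1+b)/2)^d$ and Lemma~\ref{lem:convex} applies. This
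proves~\eqref{eq:charge}, and the same bound holds for right vertices.

Now let $[u,w]$ be a matching edge, say with $\alpha(u)\geq\beta(w)$.
Then $X(w)=0$ as noted above, and $X(u)\leq J(\alpha(u),\beta(w))$. So
this edge and the edges charged to its endpoints together weigh at most
$\frac12\alpha(u)^{d+1}+\frac12\beta(w)^{d+1}$. Adding the charges of
the unmatched positive vertices, the total weight is at most
\[ \frac12\sum_u\alpha(u)_+^{\,d+1}+\frac12\sum_w\beta(w)_+^{\,d+1}, \]
which is at most $1$ by induction.
\end{proof}

\subsection{Beyond the Johnson Bound: All Finite Fields}

In this subsection and the next, we fix $t$ and assume that
$s=\min\set{q,d+1}\leq t$. The following definition records what the
induction will provide.

\begin{definition}
Let $c\geq1$. A radius $\eta\in[\frac12,1)$ is \emph{$c$-supported} for
order $d$ if
\[ \ell\bigl(\eta-\tfrac1{4q},e\bigr)\leq q^{c(e+1)}
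\qquad\text{for all }0\leq e<d. \]
\end{definition}

If $\eta$ is $c$-supported, then so is every radius in
$[\frac12,\eta]$. We write
\[ \eps=1-\eta,\qquad h=\log_q(q/\eps)\geq1. \]
Constants implied by $O(\cdot)$ depend only on $c$ and $t$.

We first show that below the minimum distance of the next higher order,
large orders are essentially no worse than small ones. The proof uses
summation along parallel lines, an operation familiar from projection
decoders such as~\cite{YA}.

\begin{lemma}\label{lem:project}
Let $e\geq0$, $0<\gamma\leq1$ and
$0\leq\theta\leq(1-\gamma)\delta_{e+1}/\delta_e$. Then
$\ell(\theta,e)\leq2\ell(\theta,e')$ for some $0\leq e'\leq e$ with
$e'+1\leq q(4+\log_q(1/\gamma))$.
\end{lemma}

\begin{proof}
Let $p_e=q\delta_{e+1}/\gamma$. Suppose that $p_e\leq\frac14$, which
forces $e\geq q-1$. We claim that
\begin{equation}\label{eq:project}
(1-p_e)\,\ell(\theta,e)\leq\ell(\theta,e-q+1).
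\end{equation}
Lists in zero variables have size $1$, so consider $f\colon\F^n\to\F$
with $n\geq1$. Choose a uniformly random direction, and coordinates
$(x,y)$ in which it is the $y$-axis. For any function $g$, put
$\bar g(x)=\sum_yg(x,y)$. If $P$ is a reduced polynomial, then $-\bar P$
is its coefficient of $y^{q-1}$. Summation does not increase the number
of disagreements, and $\delta_{e-q+1}=q\delta_e$. So $P\mapsto\bar P$
maps $L_e(f,\theta)$ into $L_{e-q+1}(\bar f,\theta)$.

Fix $P\in L_e(f,\theta)$ and let $E$ be the set where $P\neq f$, so that
$\abs E\leq\delta_{e+1}q^n$. Let $Y$ count the unordered pairs of points
of $E$ that lie on a common line in the chosen direction. There are at
least $q^{n-1}$ directions, so $\E[Y]\leq\delta_{e+1}^2q^{n+1}$. With
probability at least $1-p_e$ we therefore have
$Y<\gamma\delta_{e+1}q^n$. We show that no other list member then has
the same image as $P$.

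Let $P'\neq P$ be a codeword of order $e$ with the same image. Then
$P'-P$ has some degree $j\leq\min\set{e,q-2}$ in $y$. Its coefficient of
$y^j$ has degree at most $e-j$, so it is nonzero for at least
$\delta_{e-j}q^{n-1}$ values of $x$. On each corresponding line, $P'$
differs from $P$ in at least $q-j$ places. If the line has $m$ points of
$E$, then $P'$ differs from $f$ there in at least
$q-j-m\geq q-j-1-\binom m2$ places. By Fact~\ref{fact:basic},
\[ q^n\Delta(f,P')\geq(q-j-1)\delta_{e-j}q^{n-1}-Y
\geq\delta_{e+1}q^n-Y>(1-\gamma)\delta_{e+1}q^n. \]
So $P'\notin L_e(f,\theta)$. Taking the expectation of the number of
distinct images proves~\eqref{eq:project}.

Replacing $e$ by $e-q+1$ preserves the hypothesis on $\theta$ and
multiplies $p_e$ by $q$. Apply~\eqref{eq:project} repeatedly until
reaching an order $e'$ with $p_{e'}>\frac14$. The values of $p_e$ used
sum to at most $\frac12$, so $\ell(\theta,e)\leq2\ell(\theta,e')$.
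Finally,
$q^{-\lfloor(e'+1)/(q-1)\rfloor}\geq\delta_{e'+1}>\gamma/q^3$, which
gives the bound on $e'$.
\end{proof}

Next comes the partitioning argument, modeled on that of~\cite{GP}.

\begin{lemma}\label{lem:partition}
If $\eta$ is $c$-supported for order $d$, then
\[ \log_q\ell(\eta,d,n)=O\bigl(n\cdot\min\set{d+1,h}+(d+1)h\bigr). \]
\end{lemma}

\begin{proof}
Let $\Lambda=q^{cd}$, so that $\ell(\eta-\frac1{2q},e)\leq\Lambda$ for
all $e<d$. Define
\[ \theta_e=\min\Bigl\{\eta-\frac1{2q},\
\Bigl(1-\frac\eps2\Bigr)\frac{\delta_{e+1}}{\delta_e}\Bigr\},\qquad
A=\max_{e<d}\ell(\theta_e,e), \]
with $A=1$ if $d=0$. Then $A\leq\Lambda$. Lemma~\ref{lem:project} with
$\gamma=\eps/2$, together with the hypothesis, also gives
$A\leq2q^{cq(4+h)}$. Since $q\leq t$ or $d<t$, these two bounds imply
\begin{equation}\label{eq:A}
\log_qA=O(\min\set{d+1,h}).
\end{equation}

Put $\kappa=1+q/(2s^2)$ and $\eps_r=\kappa^r\eps$, and let $R$ be the
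least integer with $\eps_R>\frac12$. Bernoulli's inequality gives
$\kappa\geq q^{1/(2s^2)}$, so $R\leq2s^2h$. For $0\leq r\leq R$ define
\[ F(n,r)=\max_{d'\leq d}\ell(1-\eps_r,d',n). \]
We have $F(0,r)\leq1$ and $F(n,R)\leq1$.

Let $n\geq1$, $r<R$ and $d'\leq d$, and fix a word $f$. We count the
$P\in L_{d'}(f,1-\eps_r)$ for which a given tuple $a$ is sorted. There
are at most $q^s$ tuples. Use~\eqref{eq:newton}
and~\eqref{eq:residual} for order $d'$, and choose $Q_0,Q_1,\ldots$ in
turn. At most one $P$ has all $\eta_i<\frac12$. For the others, fix the
first index $j$ with $\eta_j\geq\frac12$. Then $Q_0,\ldots,Q_{j-1}$ are
determined. By Lemma~\ref{lem:tradeoff},
\begin{equation}\label{eq:later}
\eta_k\leq\eta-\tfrac1{2q}\qquad\text{for all }k>j,
\end{equation}
and $\eta_j\leq1-\eps_r$. There are two cases.

\emph{Case 1: $\eta_j\leq1-\eps_{r+1}$.} There are at most $F(n-1,r+1)$
choices for $Q_j$. By~\eqref{eq:later}, there are at most $\Lambda$
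choices for each later $Q_k$.

\emph{Case 2: $\eta_j>1-\eps_{r+1}$.} There are at most $F(n-1,r)$
choices for $Q_j$. For $k>j$, sortedness and Fact~\ref{fact:basic} give
\[ (k-j)\rho_j+(q-k)\rho_k\leq q(1-\eps_r)\delta_{d'}
\leq(q-j)(1-\eps_r)\delta_{d'-j}. \]
Substitute $\rho_j\geq(1-\kappa\eps_r)\delta_{d'-j}$, and use
$\frac{k-j}{q-k}\leq\frac s{q-s+1}\leq\frac{s^2}q$. This yields
\[ \frac{\rho_k}{\delta_{d'-j}}
\leq1-\eps_r+(\kappa-1)\eps_r\cdot\frac{k-j}{q-k}
\leq1-\frac{\eps_r}2\leq1-\frac\eps2. \]
Since $\delta_{d'-j}\leq\delta_{d'-k+1}$, this and~\eqref{eq:later} show
that $\eta_k\leq\theta_{d'-k}$. So each later $Q_k$ has at most $A$
choices.

Altogether,
\[ F(n,r)\leq q^s\bigl(1+s\Lambda^sF(n-1,r+1)+sA^sF(n-1,r)\bigr). \]
Induction on $n$ gives $F(n,r)\leq(3sq^sA^s)^n\Lambda^{s(R-r)}$. Now
take $r=0$, and apply~\eqref{eq:A} and $R=O(h)$.
\end{proof}

\subsection{Removing the Dependence on the Dimension}

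The next lemma says that on almost every hyperplane, all the nearby
codewords come from nearby global codewords. Its proof uses two ideas
from low-degree testing: the near-transitivity of the consistency graph,
due to Raz and Safra~\cite{RS}, and the gluing of polynomials given on
hyperplanes, as in~\cite{BKSSZ,HSS}.

\begin{lemma}\label{lem:glue}
Let $e\geq0$, $\rho\geq0$ and $0<\tau\leq1$. Suppose that in every
dimension, every ball of relative radius $\rho+\tau$ contains at most
$\Lambda$ codewords of order $e$. Let $g\colon\F^n\to\F$. Call a
hyperplane $H$ \emph{exceptional} for $g$ if it carries a codeword $Q_H$
of order $e$ with $\Delta(g|_H,Q_H)\leq\rho$ that is not the restriction
of any $G\in\RM en$ with $\Delta(g,G)\leq\rho+\tau$. Then at most
$(q^{e+1}\Lambda/\tau)^C$ hyperplanes are exceptional, where $C$ is an
absolute constant.
\end{lemma}

\begin{proof}
At the cost of a factor $q$, it suffices to bound the size $M$ of a
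family of pairwise nonparallel exceptional hyperplanes. Fix a codeword
$Q_H$ as in the statement for each member. Form a graph on the family by
joining distinct $H,H'$ when $Q_H=Q_{H'}$ on $H\cap H'$. Let $k$ be the
least integer with $q^k\geq16\Lambda q^e/\tau^2$, and let
$p=q^{-(k+1)}$. We may assume that $M\geq16\Lambda/p$, since otherwise
we are done.

\emph{The graph is dense.} Let $\varphi\colon\F^k\to\F^n$ be a uniformly
random affine map. Its image lies in $H$ with probability $p$, and in
$H\cap H'$ with probability $p^2$ when $H\neq H'$. Conditioned on either
event, its $q^k$ values are pairwise independent and uniform in that
subspace. Call $H$ \emph{good} if it contains the image and
$\Delta(g\circ\varphi,Q_H\circ\varphi)\leq\rho+\tau$. By Chebyshev's
inequality, $H$ is good with probability at least
$p(1-1/(\tau^2q^k))\geq p/2$.

Let $X$ be the number of good hyperplanes. Their codewords
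$Q_H\circ\varphi$ take at most $\Lambda$ values. So at least
$X^2/\Lambda$ ordered pairs of good hyperplanes, including pairs with
$H=H'$, satisfy $Q_H\circ\varphi=Q_{H'}\circ\varphi$. If $H,H'$ are
distinct and nonadjacent, their codewords differ on at least a $q^{-e}$
fraction of $H\cap H'$. By Chebyshev's inequality, such a pair is
counted with probability at most $p^2q^{e-k}\leq p^2/(16\Lambda)$. If
$D$ is the sum of the degrees in the graph, then
\[ \frac{M^2p^2}{4\Lambda}\leq\frac{\E[X^2]}\Lambda
\leq Mp+Dp^2+\frac{M^2p^2}{16\Lambda}. \]
As $Mp\leq M^2p^2/(16\Lambda)$, we obtain $D\geq M^2/(8\Lambda)$.

\emph{The graph has a large clique.} Let $H,H'$ be distinct and
nonadjacent. The nonzero codeword $Q_H-Q_{H'}$ on $H\cap H'$ vanishes on
$H\cap H'\cap H''$ for every common neighbor $H''$. By
Fact~\ref{fact:basic}(3), the normals of the common neighbors span a
space of dimension at most $e$ modulo the normals of $H$ and $H'$. So
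there are fewer than $q^{e+2}$ common neighbors.

For a vertex $H$, let $D_H$ be its degree, and let $b_H$ count the
ordered pairs of its neighbors that are equal or nonadjacent. Then
$\sum_Hb_H\leq(q^{e+2}-1)M^2+D\leq q^{e+2}M^2$. Let $\omega$ be the size
of the largest clique. Tur\'an's theorem, applied to the neighborhood of
$H$, gives $D_H^2\leq\omega b_H$. Therefore
\[ \frac{M^3}{64\Lambda^2}\leq\frac{D^2}M\leq\sum_HD_H^2
\leq\omega q^{e+2}M^2, \]
that is, $M\leq64\Lambda^2q^{e+2}\omega$.

\emph{Cliques are small.} It remains to show that
$\omega\leq\max\set{q^{e+1},q^2/\tau^2}$. A larger clique contains $e+2$
hyperplanes with independent normals, which we may take to be
$H_i=\set{x_i=0}$ for $1\leq i\leq e+2$. Write $Q_{H_i}$ as a reduced
polynomial in the variables other than $x_i$. Every reduced monomial of
degree at most $e$ omits some such $x_i$. By adjacency, its coefficient
in $Q_{H_i}$ is the same for all $i\leq e+2$ that it omits. These
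coefficients define $G\in\RM en$ with $G|_{H_i}=Q_{H_i}$ for all $i$.

For any other $H$ in the clique, $G|_H-Q_H$ vanishes on each
$H\cap H_i$. Some $e+1$ of these have independent normals within $H$, so
$G|_H=Q_H$ by Fact~\ref{fact:basic}(3). By Lemma~\ref{lem:sampling},
some $H$ in the clique is not $\tau$-atypical for the set where
$G\neq g$. Then $\Delta(g,G)\leq\rho+\tau$, contrary to the choice of
$Q_H$.
\end{proof}

We can now show that list members rarely coincide on a hyperplane. The
last step of the proof is the variant of the Schwartz-Zippel lemma used
by Bhowmick and Lovett~\cite{BL}.

\begin{lemma}\label{lem:collide}
Let $\eta$ be $c$-supported for order $d$, and let $P\in L_d(f,\eta)$
satisfy $\Delta(f,P)\geq\delta_d/2$. There are at most $q^{O(d+h)}$
hyperplanes on which $P$ coincides with some other member of
$L_d(f,\eta)$.
\end{lemma}

\begin{proof}
Let $g=f-P$, $\Lambda=q^{cd}$ and $\tau=\eps\delta_d/(8q)$. Note that
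$1/\tau=q^{O(d+h)}$. We mark a set of hyperplanes, and then show that no
unmarked hyperplane has the stated property.

Fix a tuple $a$ of $s$ distinct field elements, with its polynomials
$\pi_j$. Define \emph{admissible} sequences of codewords on $\F^n$
recursively, starting with the empty sequence. If $1\leq j<s$ and
$(G_1,\ldots,G_{j-1})$ is admissible, its \emph{next word} is
\[ g_j=\frac{g-\sum_{1\leq i<j}\pi_i(a_j)G_i}{\pi_j(a_j)}, \]
and $(G_1,\ldots,G_j)$ is admissible for each
$G_j\in L_{d-j}(g_j,\eta-\frac1{4q})$. There are at most
$sq^s\Lambda^s$ pairs consisting of a tuple and an admissible sequence.
For a sequence of the full length $s-1$, define
\[ \Gamma(x,y)=\sum_{j=1}^{s-1}\pi_j(y)G_j(x),\qquad
E_y=\set{x\in\F^n:\Gamma(x,y)\neq g(x)}\quad(y\in\F). \]
Ranging over all tuples and admissible sequences, mark every hyperplane
that is parallel or equal to one of the following:
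\begin{enumerate}
\item a hyperplane that is $\tau$-atypical for the support of $g$, or
  for one of the sets $E_y$;
\item a hyperplane that is exceptional for one of the words $g_j$, in
  the sense of Lemma~\ref{lem:glue} with $e=d-j$ and
  $\rho=(\eta-\frac3{8q})\delta_{d-j}$.
\end{enumerate}
Lemma~\ref{lem:glue} applies because
$\rho+\tau\leq(\eta-\frac1{4q})\delta_{d-j}$. By that lemma and
Lemma~\ref{lem:sampling}, we have marked $q^{O(d+h)}$ hyperplanes.

Suppose that $P'\neq P$ is in $L_d(f,\eta)$ and that $W=P'-P$ vanishes
on an unmarked hyperplane $\set{\lambda=a_0}$, where $\lambda$ is a
linear form. Let $a_1,\ldots,a_{q-1}$ be the other field elements, and
let $\rho_j$ be the distance between $W$ and $g$ on
$\set{\lambda=a_j}$. Order the elements so that
$\rho_1\leq\cdots\leq\rho_{q-1}$. Since $W$ vanishes on
$\set{\lambda=a_0}$ and this hyperplane is unmarked,
$\rho_0\geq\delta_d/2-\tau\geq3\delta_d/8$. Hence, for $1\leq j<s$,
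\begin{equation}\label{eq:slices}
\rho_j\leq\frac{q\eta\delta_d-\rho_0}{q-j}
\leq\Bigl(\eta-\frac3{8q}\Bigr)\delta_{d-j}.
\end{equation}

We construct an admissible sequence for $a=(a_0,\ldots,a_{s-1})$ such
that, for each $1\leq j\leq s$, the codeword
\[ W_j=W-\sum_{1\leq i<j}\pi_i(\lambda)G_i\in\RM dn \]
vanishes wherever $\lambda\in\set{a_0,\ldots,a_{j-1}}$. This holds for
$j=1$. Suppose it holds for some $j<s$. By the observation
after~\eqref{eq:newton}, the restriction of $W_j/\pi_j(a_j)$ to
$\set{\lambda=a_j}$ has degree at most $d-j$. Its distance from $g_j$ on
that hyperplane is $\rho_j$. The hyperplane is not exceptional for
$g_j$, so by~\eqref{eq:slices} the restriction extends to some
$G_j\in L_{d-j}(g_j,\eta-\frac1{4q})$. With this choice, $W_{j+1}$
vanishes on the next slice as well.

Finally $W_s$ vanishes on $s$ parallel hyperplanes, so it is zero. Thus
$W(x)=\Gamma(x,\lambda(x))$. As $W\neq0$, there is a largest $j\geq1$
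with $G_j\neq0$. For at least a $\delta_{d-j}$ fraction of all $x$, the
polynomial $\Gamma(x,y)-g(x)$ has degree exactly $j$ in $y$. So the
average over $y$ of the density of $E_y$ in $\F^n$ is at least
$(1-j/q)\delta_{d-j}\geq\delta_d$. On the other hand, $\Delta(g,W)$ is
the average over $y$ of the density of $E_y$ in $\set{\lambda=y}$. These
hyperplanes are all unmarked, so
\[ \Delta(f,P')=\Delta(g,W)\geq\delta_d-\tau>\eta\delta_d, \]
a contradiction.
\end{proof}

\begin{lemma}\label{lem:step}
Let $\eta\in[\frac12,1)$, and suppose that $\eta^*=\eta+\eps/(8q)$ is
$c$-supported for order $d$. Then $\log_q\ell(\eta,d)=O((d+1)h)$.
\end{lemma}

\begin{proof}
Every $\eta'\in[\eta,\eta^*]$ is $c$-supported and has
$1-\eta'\geq\eps/2$. So a single bound $B=q^{O(d+h)}$ serves in
Lemma~\ref{lem:collide} for all such $\eta'$.

Let $n\geq1$ and $f\colon\F^n\to\F$, and choose a uniformly random
hyperplane $H$. Delete $P$ from $L_d(f,\eta')$ if $H$ is
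$q^{-n/3}$-atypical for the set where $P\neq f$. Also delete $P$ if
$\Delta(f,P)\geq\delta_d/2$ and $P$ coincides on $H$ with another member
of the original list. There are at least $q^n$ hyperplanes, so by
Lemmas~\ref{lem:sampling} and~\ref{lem:collide} each $P$ is deleted with
probability at most $p_n=q^{2-n/3}+Bq^{-n}$. At most one list member is
closer to $f$ than $\delta_d/2$, so the survivors have distinct
restrictions to $H$. It follows that
\[ (1-p_n)\,\ell(\eta',d,n)\leq
\ell\bigl(\eta'+q^{-n/3}/\delta_d,\ d,\ n-1\bigr). \]
Choose $n_0=O(d+h)$ such that $\sum_{n>n_0}p_n\leq\frac12$ and
$\sum_{n>n_0}q^{-n/3}/\delta_d\leq\eps/(8q)$. Iterating from
$\eta'=\eta$ keeps the radius in $[\eta,\eta^*]$, and gives
\[ \ell(\eta,d,n)\leq2\,\ell(\eta^*,d,\min\set{n,n_0}) \]
for all $n$. Now apply Lemma~\ref{lem:partition} to $\eta^*$, and use
$(d+h)\min\set{d+1,h}\leq2(d+1)h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
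We show by induction on $i\geq0$ that there is $C_i\geq1$, depending
only on $i$ and $t$, with
\begin{equation}\label{eq:layer}
\ell(\eta,d)\leq\Bigl(\frac q{1-\eta}\Bigr)^{C_i(d+1)}
\end{equation}
for all $q,d$ with $\min\set{q,d+1}\leq t$ and all $\eta\in[0,1)$ such
that $\eta<\frac12+\frac i{8q}$ or $d<i$. For $\eta<\frac12$ this is the
unique-decoding bound, which settles $i=0$.

Suppose that $\eta\geq\frac12$ and $d$ meet the condition for $i+1$.
Then $\eta-\frac1{8q}$ and any $e<d$ meet the condition for $i$, so
\[ \ell\bigl(\eta-\tfrac1{8q},e\bigr)\leq(8q^2)^{C_i(e+1)}
\leq q^{5C_i(e+1)}. \]
Thus $\eta+\eps/(8q)$ is $5C_i$-supported for order $d$, and
Lemma~\ref{lem:step} supplies $C_{i+1}$. Since $q\leq t$ or $d<t$, the
case $i=4t$ covers every $\eta<1$.

It remains to remove $q$ from~\eqref{eq:layer}. If $q\leq2t/\eps^2$,
then $q/\eps\leq(2/\eps)^{3+\log_2t}$ and we are done. Otherwise $d<t$,
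and the usual Johnson argument applies. Each of the $L$ list members
agrees with $f$ on at least an $\eps$ fraction of the points, and any
two agree with each other on at most a $d/q\leq\eps^2/2$ fraction. If
$X$ counts the members that agree with $f$ at a random point, then
$L^2\eps^2\leq\E[X^2]\leq L+L^2\eps^2/2$. Hence $L\leq2/\eps^2$.
\end{proof}

\subsection{Lower Bounds}

As in~\cite{GKZ,GP}, the received word is the indicator of a point, and
the list contains many minimum-weight codewords through that point.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Adding unused variables preserves distances, so assume $n=m+k$. Let $f$
be the indicator of the origin. Put $b=d-(m-1)(q-1)\in[1,q-1]$, and fix
a set $T$ of $b$ nonzero field elements. For each $k$-dimensional linear
subspace $U$, choose linear forms $\lambda_1,\ldots,\lambda_m$ whose
common kernel is $U$, and let
\[ P_U=\prod_{i<m}(1-\lambda_i^{q-1})\cdot\prod_{z\in T}(1-\lambda_m/z)
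\in\RM dn. \]
Its support has size $(q-b)q^k=\delta_dq^n$, and $P_U(0)=1$. Therefore
\[ \Delta(f,P_U)=\Bigl(1-\frac1{(q-b)q^k}\Bigr)\delta_d
\leq(1-\eps)\delta_d. \]
The subspace $U$ is exactly the set of vectors all of whose multiples
lie in the support of $P_U$. So the $P_U$ are distinct. Counting the
graphs of linear maps $\F^k\to\F^m$ gives at least $q^{km}$ of them.

For the last assertion, take $q=2$ and $n=d+1$. The code then consists
of all words of even weight, and $f$ differs in exactly one place from
$2^{d+1}$ of them. Theorem~\ref{thm:cube} gives the matching upper
bound.
\end{proof}

\section{List-Decoding Algorithms}\label{sec:alg}

\subsection{All Finite Fields}

Algorithm~\ref{alg:general} tries every possible order for the first $s$
slices. It uses Lemma~\ref{lem:tradeoff} to set the radius of each
recursive call.

\begin{algorithm}[ht]
\caption{\textsc{ListDecodeRM}: list decoding over $\F_q$.}
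\label{alg:general}
\begin{algorithmic}[1]
\REQUIRE $f\colon\F^n\to\F$, an order $d\geq0$, and $\eta\in[0,1)$.
\ENSURE The list $L_d(f,\eta)$.
\IF{$n=0$} \RETURN $\set f$. \ENDIF
\FORALL{tuples $a$ of $s=\min\set{q,d+1}$ distinct field elements}
\STATE let $S_0$ contain only the empty sequence, and let
  $S_1,\ldots,S_s$ be empty.
\FOR{$j=0,\ldots,s-1$}
\FORALL{$(Q_0,\ldots,Q_{j-1})\in S_j$}
\STATE compute $f_j$ and $\eta_0,\ldots,\eta_{j-1}$
  by~\eqref{eq:residual}.
\STATE add $(Q_0,\ldots,Q_j)$ to $S_{j+1}$ for each
  $Q_j\in\textsc{ListDecodeRM}\bigl(f_j,\,d-j,\,
  \eta-\frac1q\sum_{i<j}\eta_i\bigr)$.
\ENDFOR
\ENDFOR
\STATE form a candidate $P$ from each member of $S_s$
  by~\eqref{eq:newton}.
\ENDFOR
\RETURN the distinct candidates with $\Delta(f,P)\leq\eta\delta_d$.
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:alg}, general case]
Correctness is by induction on $n$, the case $n=0$ being clear. Let
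$P\in L_d(f,\eta)$, and consider a tuple sorted for $f$ and $P$. By
Lemma~\ref{lem:tradeoff}, each of the coefficients $Q_0,Q_1,\ldots$ of
$P$ is returned by the corresponding call, so $P$ is a candidate. The
last line discards everything outside the list.

For the running time, let $s$ refer to the initial call, whose radius is
$1-\eps$. Neither the order nor the radius ever increases. So by
Theorem~\ref{thm:main}, every list returned has size at most
$L=(2/\eps)^{c_s(d+1)}$.

Say that a recursive call is \emph{light} if its values
$\eta_0,\ldots,\eta_{j-1}$ are all below $\frac12$, and \emph{heavy}
otherwise. By unique decoding, each choice of $a$ and $j$ produces at
most one light call. So an invocation makes at most $sq^s$ light calls
and at most $sq^sL^s$ heavy calls. A heavy call lowers the order by at
least $1$ and the radius by at least $\frac1{2q}$. Moreover, only an
invocation of radius at least $\frac12$ can make one. Hence any chain of
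nested calls contains at most $\min\set{d,q}\leq s$ heavy calls.

Summing over the patterns of light and heavy calls, the number of
invocations at depth $m\leq n$ is at most
\[ 2^m(sq^s)^mL^{s^2}\leq N^{s+2}L^{s^2}. \]
Outside its recursive calls, each invocation takes time
$sq^sL^s\cdot\poly(N)$, using radix sort to remove duplicates. The total
is $N^{O(s)}L^{O(s^2)}$, as required.
\end{proof}

\subsection{The Binary Case}

Over $\F_2$ we return to the notation $\sigma_d$ for slack. The task is
to list all $P$ with $\sigma_d(f,P)\geq\eps$. If half $b\in\bit$ of $P$
is $u$ and the other half is $u+v$, then
\begin{equation}\label{eq:slack}
\sigma_d(f,P)=\sigma_{d-1}(f_{1-b}-u,v)-\frac{1-\sigma_d(f_b,u)}2.
\end{equation}
We need a unique decoder. Faster ones are classical, but the following
suffices.

\begin{lemma}\label{lem:unique}
Over $\F_2$, one can find the codeword of slack greater than $\frac12$,
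or report that there is none, in time $O(3^n)$.
\end{lemma}

\begin{proof}
If $n=0$ or $d=0$, try both constants. Otherwise, recursively decode
$f_0$ and $f_1$ at order $d$. Among the answers, take one of largest
slack, say $u$ on half $b$. Decode $f_{1-b}-u$ at order $d-1$, assemble
the result, and check its slack. Report that there is none if no
codeword is obtained or the check fails. There are at most three
recursive calls, so the time is $O(3^n)$.

Suppose that $P=[P_0,P_1]$ has slack above $\frac12$, and that its
halves have slacks $\alpha\geq\beta$, without loss of generality. Then
$\alpha+\beta>1$, so $\alpha>\frac12$, $\beta>0$, and the first call
returns $P_0$. By the triangle inequality, any codeword other than $P_1$
has slack at most $1-\beta<\alpha$ with respect to $f_1$. So the chosen
$u$ is a true half of $P$. In the third call the correct answer has
slack $(1+\beta)/2$ or $(1+\alpha)/2$, and both exceed $\frac12$.
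\end{proof}

\begin{algorithm}[ht]
\caption{\textsc{ListDecodeBinary}: list decoding over $\F_2$.}
\label{alg:binary}
\begin{algorithmic}[1]
\REQUIRE $f\colon\F_2^n\to\F_2$, an order $d\geq0$, and $0<\eps\leq1$.
\ENSURE The list $L_d(f,1-\eps)$.
\IF{$n=0$ or $d=0$ or $\eps>\frac12$}
\RETURN the list, found by trying both constants or by
  Lemma~\ref{lem:unique}.
\ENDIF
\FORALL{$b\in\bit$ and $u\in\textsc{ListDecodeBinary}(f_b,d,\eps)$}
\STATE let $\alpha=\sigma_d(f_b,u)$ and $\eps'=\eps+(1-\alpha)/2$.
\FORALL{$v\in\textsc{ListDecodeBinary}(f_{1-b}-u,d-1,\eps')$}
\STATE record the word whose half $b$ is $u$ and whose other half is
  $u+v$.
\ENDFOR
\ENDFOR
\RETURN the distinct recorded words.
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:alg}, binary case]
A codeword of slack at least $\eps$ has a half of slack at least $\eps$.
So by~\eqref{eq:slack} and induction, Algorithm~\ref{alg:binary} records
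exactly the members of the list, each at most twice.

We show by induction on $n$ that the running time is at most
$K(n+1)3^n\eps^{-(d+1)}$, for a large absolute constant $K$. This is
clear for the cases in the first line. Otherwise, put
$Z=Kn3^{n-1}\eps^{-(d+1)}$. The two calls of order $d$ cost at most
$2Z$.

Consider a call of order $d-1$ with $\eps'\leq\frac12$. Since
$\alpha\eps'-\eps=(1-\alpha)(\frac12-\eps')\geq0$, we have
\[ (\eps')^{-d}\leq\tfrac12(\eps')^{-(d+1)}
\leq\tfrac12\,\alpha^{d+1}\eps^{-(d+1)}. \]
So this call costs at most $\frac12\alpha^{d+1}Z$. By
Theorem~\ref{thm:cube}, the values $\alpha^{d+1}$ sum to at most $1$ for
each $b$. All such calls together therefore cost at most $Z$.

By Theorem~\ref{thm:cube} again, there are at most $2\eps^{-(d+1)}$
pairs $(b,u)$ and at most $2\eps^{-(d+1)}$ recorded words. Each call
with $\eps'>\frac12$ costs $O(3^n)$ by Lemma~\ref{lem:unique}. The
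remaining work, including a radix sort, is $O(2^n)$ per pair and per
word. The total is $3Z+O(3^n\eps^{-(d+1)})$, with an implied constant
independent of $K$. This completes the induction, and
$3^n=N^{\log_23}$.
\end{proof}

\section{Discussion and Open Problems}\label{sec:open}

The constant $c_t$ that we obtain in Theorem~\ref{thm:main} grows very
rapidly with $t$, so the theorem says little when the field and the
order are both large. Does the inequality
\[ \sum_{P\in\RM dn}\bigl(1-\Delta(f,P)/\delta_d\bigr)_+^{\,d+1}\leq1 \]
hold over every finite field? Our proof for $q=2$ relies on the matching
given by~\eqref{eq:pair}, which is not available in general.

Over $\F_2$, the exponent $d+1$ is attained at $\eps=\frac12$, but for
small $\eps$ our upper and lower bounds differ by a factor of $1/\eps$.
It would be interesting to determine the exact exponent as $\eps\to0$
for each $d\geq2$.

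On the algorithmic side, can the factor $N^{\log_23}$ be made nearly
linear for all orders at once, while keeping the factor
$\eps^{-(d+1)}$? Finally, our dimension reduction over $\F_q$ uses all
affine hyperplanes, whereas the proof on the cube uses only coordinate
slices. A common generalization might give optimal list sizes for
polynomials on arbitrary product sets.

\end{document}
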